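# A uniform spectral gap for eigenform loci and Hurwitz spaces of torus covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that in each genus the $\mathrm{SL}_2(\mathbb R)$-actions on the spaces of simply branched torus covers have a spectral gap independent of the degree. In genus two the same holds for the eigenform loci, independently of the discriminant. The proof shows that almost invariant functions are almost constant along the Rel foliation, and then moves them to a homogeneous space. As applications we obtain a uniform rate of mixing for the geodesic flow and a family of expanders built from mapping class group actions.

## 1. Introduction

The group $G=\mathrm{SL}_2(\mathbb R)$ acts on each stratum of area-one translation surfaces. By work of Eskin, Mirzakhani and Mohammadi [EM, EMM], every orbit closure $\mathcal L$ is linear in period coordinates and carries a natural ergodic probability measure $\nu_{\mathcal L}$. We call these orbit closures *loci*. Rates of mixing and equidistribution in $\mathcal L$ are governed by the representation of $G$ on $L^2_0(\mathcal L)$, the space of functions of mean zero.

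A sequence of unit vectors $f_i$ in unitary representations of $G$ is *almost invariant* if $\|gf_i-f_i\|\to0$ for every $g\in G$. The convergence is then automatically uniform on compact sets. A family of loci has a *uniform spectral gap* if there is no almost invariant sequence $f_i\in L^2_0(\mathcal L_i)$ with all $\mathcal L_i$ in the family.

The first example occurs in genus one. The closed orbits in the stratum of tori with two marked points are quotients of $G$ by congruence groups, and Selberg's theorem [Se] says that they have a uniform spectral gap.

In higher genus, Avila, Gouëzel and Yoccoz [AGY] proved that each stratum component has a spectral gap, and Avila and Gouëzel [AG] proved this for each individual locus. There is no uniformity over all genera, because every finite index subgroup of $\Gamma(2)$ containing $-I$ is a Veech group [EMcR]. Magee [Ma] obtained uniformity over congruence covers of a stratum component.

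This leaves the problem of uniformity for the infinite families of loci inside one stratum. For closed orbits in $\mathcal H(2)$ it is the subject of McMullen's expander conjecture, see [JM]. In this paper we solve the problem for the families at the opposite extreme, in which the singularities move freely.

### 1.1. Spectral gaps in a fixed stratum

Fix $g\ge2$, and consider the principal stratum $\mathcal H(1,\dots,1)$, with unlabeled singularities. For $d\geq 2$, let $\mathcal T_d$ consist of the surfaces whose absolute periods form a lattice of covolume $1/d$. These are the primitive degree $d$ covers of tori with $2g-2$ simple ramification points. The space $\mathcal T_d$ is connected [BE, GK] and is a locus.

**Theorem 1.1.** *For each $g\ge 2$, the loci $\mathcal T_d$, $d\ge2$, have a uniform spectral gap.*

In genus two there are also the eigenform loci $\mathcal E_D\subset\mathcal H(1,1)$ of Calta and McMullen [C, Mc1]. Here $D\ge4$ is congruent to $0$ or $1$ modulo $4$, and $\mathcal E_{d^2}=\mathcal T_d$. McMullen showed that they are connected, and that the only other loci in genus two are the strata and closed orbits.

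**Theorem 1.2.** *The loci $\mathcal E_D$ have a uniform spectral gap. Hence so does the family of all loci in genus two other than closed orbits.*

Let $g_t=\operatorname{diag}(e^t,e^{-t})$. The standard estimate for matrix coefficients [R] gives the following.

**Corollary 1.3.** *There are $C,\delta>0$, depending only on the genus, such that for every locus $\mathcal L$ in Theorems 1.1 and 1.2 and all rotation invariant $f,f'\in L^2_0(\mathcal L)$,*
$$|\langle f\circ g_t,f'\rangle|\le Ce^{-\delta|t|}\|f\|\,\|f'\|.$$

Theorem 1.1 also has a purely combinatorial consequence. Let $n\ge2$ be even. Let $X_d$ be the set of tuples $(a,b,c_1,\dots,c_n)$ which generate the symmetric group $S_d$ and satisfy
$$[a,b]\,c_1\cdots c_n=1,\qquad c_1,\dots,c_n\text{ are transpositions},$$
taken up to simultaneous conjugation. The mapping class group $\mathrm{Mod}_{1,n}$ of a torus with $n$ unordered punctures acts on $X_d$.

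**Theorem 1.4.** *Fix $n$ and a finite generating set of $\mathrm{Mod}_{1,n}$. The Schreier graphs of the actions on $X_d$, $d\ge2$, form a family of expanders.*

In other strata we obtain a slightly weaker statement.

**Theorem 1.5.** *Let $\mathcal H$ be a connected stratum with at least two singularities. There is a finite union $\mathcal Z$ of proper loci in $\mathcal H$ with the following property. The connected components of the spaces of primitive torus covers in $\mathcal H$, of all degrees, which are not contained in $\mathcal Z$ have a uniform spectral gap.*

The constants in these results are not effective. The method needs Rel deformations, and gives nothing for closed orbits.

Kapovich [Ka] related absolute periods to dynamics on $\mathrm{Sp}_{2g}(\mathbb Z)\backslash \mathrm{Sp}_{2g}(\mathbb R)$. Calsamiglia, Deroin and Francaviglia [CDF] showed that spaces of forms with given absolute periods are usually connected. They used this to transfer closed invariant sets and ergodicity between that homogeneous space and the Rel foliation. We use the same connectedness to transfer a spectral gap for $G$.

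There are two obstacles. Almost invariant functions might concentrate on small sets, and they might oscillate rapidly along Rel leaves. For an action of $G\ltimes\mathbb R^2$, the second possibility is excluded by Kazhdan's argument for relative property (T) [Kz, Bu]. The Rel operations do not form a group action, but we show that their local commutativity is enough.

### 1.2. Guide to the paper

In §2 we describe the Rel operations and the homogeneous model, and state Theorem 2.5, from which the results above follow. Its proof occupies §§3–5. In §3 we rule out concentration, and in §4 we rule out oscillation. In §5 we construct almost invariant functions on the homogeneous space. In §6 we deduce the theorems of the introduction.

## 2. Strata and absolute periods

### 2.1. The period map

Throughout, $\mathcal H$ is a connected stratum of area-one surfaces of genus $g\ge2$, with $n\ge2$ unlabeled singularities and no marked points.

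Let $\widetilde{\mathcal H}$ be the space of surfaces $M\in\mathcal H$ equipped with a symplectic basis of $H_1(M;\mathbb Z)$. It is a manifold. The group $\Gamma=\mathrm{Sp}_{2g}(\mathbb Z)$ acts on it properly, commuting with $G$, and the quotient is $\mathcal H$. We identify functions and measures on $\mathcal H$ with $\Gamma$-invariant ones on $\widetilde{\mathcal H}$.

The classes of $dx$ and $dy$ define a $\Gamma\times G$-equivariant submersion
$$\operatorname{Per}:\widetilde{\mathcal H}\to\Omega=\{(\xi,\eta)\in\mathbb R^{2g}\times\mathbb R^{2g}:\ \xi\cdot\eta=1\},$$
where $\xi\cdot\eta$ is the intersection pairing. The components of its fibers are the *Rel leaves*. We write $\Omega_0$ for its image, which is open and invariant.

Near any point we can number the singularities and choose paths from the first one to the others. The holonomies of these paths, together with $\operatorname{Per}$, are local coordinates. A *box* is a relatively compact open set which in such coordinates has the form $B=U\times P$, where $U\subset\Omega_0$ is open and $P\subset(\mathbb R^2)^{n-1}$ is a product of discs. We call $U$ the *base* of $B$.

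Coordinate changes preserve Lebesgue measure on the fibers. Hence every $\Gamma\times G$-invariant Radon measure $m$ on $\Omega$ defines a $G$-invariant measure $\nu_m$ on $\mathcal H$, equal to $m\otimes\mathrm{Leb}$ in each box. Let $m_\infty$ be the smooth $\mathrm{Sp}_{2g}(\mathbb R)$-invariant measure for which $\nu_{m_\infty}$ is the Masur–Veech probability measure $\nu_{\mathcal H}$. By Moore's ergodicity theorem, $\Omega_0$ has full $m_\infty$-measure.

**Theorem 2.1** ([Mc2, CDF, Wi]). *For $m_\infty$-almost every $p\in\Omega_0$, the fiber $\operatorname{Per}^{-1}(p)$ is connected.*

For the principal stratum this is due to McMullen when $g\le3$, and to Calsamiglia, Deroin and Francaviglia in general. They work in the Hodge bundle, where the fiber is a connected complex manifold. Removing the forms with a multiple zero removes a proper analytic subset, which does not disconnect it. The case of other connected strata is due to Winsor, and we need it only for Theorem 1.5.

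### 2.2. The Rel operations

Let $\widehat{\mathcal H}$ be the finite manifold cover of $\mathcal H$ obtained by labeling the singularities and choosing a level $3$ structure. Fix one singularity. For $v\in\mathbb R^2$, let $\tau_v$ move it along a straight segment with holonomy $v$, keeping the absolute periods and the other singularities fixed. Thus $\tau_v$ is the time-one map of a Rel vector field, and is defined on an open set.

We use the following facts from Bainbridge, Smillie and Weiss [BSW, §§4, 6]. Part (ii) was first proved by Minsky and Weiss [MW].

**Proposition 2.2.**

(i) *For $g\in G$ we have $g\tau_v=\tau_{gv}\,g$, with the same domain of definition.*

(ii) *If $M$ has no saddle connection parallel to $v$, then $\tau_vM$ is defined.*

(iii) *For each compact $K\subset\widehat{\mathcal H}$ there is $r>0$ such that $\tau_{v'}\tau_vM=\tau_{v+v'}M$ for all $M\in K$ and $|v|,|v'|\le r$.*

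A surface has only countably many saddle connection directions, and $\nu_m$ is rotation invariant. So by (ii), each $\tau_v$ is defined $\nu_m$-almost everywhere. It has inverse $\tau_{-v}$ and is a translation of the fibers in local coordinates, so it preserves $\nu_m$. The identity in (iii) fails in general for large $v,v'$.

### 2.3. Free loci and the homogeneous model

We call a locus in $\mathcal H$ *free* if it is a component of the space of primitive torus covers of some degree, or if it is one of the $\mathcal E_D$. A free locus $\mathcal L$ is a union of Rel leaves, and is locally the product of a $G$-orbit and a Rel leaf. Therefore $\operatorname{Per}$ maps its preimage in $\widetilde{\mathcal H}$ onto a single $\Gamma\times G$-orbit $O\subset\Omega$.

Let $\mathbf G=\mathrm{Sp}_{2g}(\mathbb R)$ and $Y=\Gamma\backslash\mathbf G$. Fix $p_0\in\Omega$ and put $\pi(x)=xp_0$. This identifies $\Omega$ with $\mathbf G/H$, where $H=\mathrm{Sp}_{2g-2}(\mathbb R)$. The stabilizer of the plane spanned by $p_0$ is
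$$L=\mathrm{SL}_2(\mathbb R)\times H.$$
Right multiplication by an element of $L$ covers the action of an element of $G$ on $\Omega$.

Integrating Haar measure on the fibers of $\pi$ against an invariant measure $m$ gives a measure $\mu_m$ on $\mathbf G$. It descends to an $L$-invariant measure on $Y$. The measure $\mu_\infty=\mu_{m_\infty}$ is a Haar measure, so it is finite on $Y$.

For the orbit $O$ of a free locus we have $\pi^{-1}(O)=\Gamma xL$ for some $x$. The group $xLx^{-1}$ is the stabilizer of the plane spanned by $[dx]$ and $[dy]$, and it is defined over $\mathbb Q$:

- For torus covers the plane is rational, and the group is $\mathrm{SL}_2\times\mathrm{Sp}_{2g-2}$.
- For $\mathcal E_D$ with $D$ not a square, the plane is an eigenspace of a self-adjoint action of $k=\mathbb Q(\sqrt D)$, and the group is $\mathrm{Res}_{k/\mathbb Q}\,\mathrm{SL}_2$.

Hence $\Gamma xL$ is a closed orbit of finite volume in $Y$, and its stabilizer is a congruence group. It follows that $O$ carries an invariant Radon measure $m$. The restriction of $\nu_m$ to $\mathcal L$ is $G$-invariant and in the Lebesgue class, so by ergodicity it is a multiple of $\nu_{\mathcal L}$. We let $m_{\mathcal L}$ be the normalization for which the multiple is $1$.

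**Proposition 2.3.** *There are a compact neighborhood $Q$ of the identity in $L$ and $C_0>0$ with the following property. Let $\mathcal L$ be a free locus and $\mu=\mu_{m_{\mathcal L}}$. Then every $\Psi\in L^2(Y,\mu)$, with mean $\overline\Psi$, satisfies*
$$\|\Psi-\overline\Psi\|^2\le C_0\int_Q\|\Psi(\,\cdot\,\ell)-\Psi\|^2\,d\ell,$$
*where $d\ell$ is Haar measure normalized to have mass one on $Q$.*

*Proof.* The inequality says that these actions of $L$ have a uniform spectral gap. This is a standard case of property $(\tau)$, see [EMV, §6].

In the rational case the stabilizer contains a product of congruence groups. Selberg's theorem applies to the first factor. For the second factor we use Kazhdan's property (T) if $g\ge3$, and Selberg's theorem if $g=2$. For $\mathrm{Res}_{k/\mathbb Q}\,\mathrm{SL}_2$ we use the bound of Gelbart and Jacquet [GJ], which is independent of the field and the level. ∎

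We say that a sequence of loci is *generic* if each proper locus in $\mathcal H$ contains only finitely many of its terms.

**Lemma 2.4.** *In the principal stratum, every sequence of distinct free loci is generic.*

*Proof.* Membership in $\mathcal T_d$ or $\mathcal E_D$ depends only on absolute periods. So each of these loci is the full preimage of its orbit $O$, and distinct loci give distinct closed $L$-orbits.

The group $L$ is semisimple, has finite centralizer, and is maximal among proper connected subgroups of $\mathbf G$. Therefore any sequence of distinct closed $L$-orbits equidistributes in $Y$ [MS, EMV]. Since $\pi$ and $\operatorname{Per}$ are open maps, the union of infinitely many distinct free loci is dense in $\mathcal H$. ∎

Our main result is the following.

**Theorem 2.5.** *If $(\mathcal L_i)$ is a generic sequence of free loci in $\mathcal H$, then there is no almost invariant sequence $f_i\in L^2_0(\mathcal L_i)$.*

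In §§3–5 we fix a generic sequence of free loci and write
$$m_i=m_{\mathcal L_i},\qquad \nu_i=\nu_{m_i},\qquad \mu_i=\mu_{m_i}.$$
Functions on $\mathcal L_i$ are extended by zero.

## 3. Nondivergence for almost invariant functions

We first show that the mass of an almost invariant sequence spreads over the whole stratum.

**Proposition 3.1.** *Let $f_i\in L^2(\mathcal L_i)$ be almost invariant. Then $|f_i|^2\nu_i\to\nu_{\mathcal H}$ weakly. If the $f_i$ have mean zero, then also $f_i\nu_i\to0$ weakly.*

*Proof.* Put $\rho_i=|f_i|^2\nu_i$. Let $\mathcal M$ be a proper locus or the empty set. For $t>0$ let
$$A\varphi(M)=\int\varphi(kg_tk'M)\,dk\,dk',$$
where $k,k'$ range over $\mathrm{SO}_2(\mathbb R)$.

By [EMM, Prop. 2.13] there are a function $V:\mathcal H\to[1,\infty]$ and constants $t,b,c>0$ with these properties:

- $V$ is finite exactly on $\mathcal H\smallsetminus\mathcal M$, and its sublevel sets are relatively compact in $\mathcal H\smallsetminus\mathcal M$.
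- $AV\le V/2+b$.
- $|\log V(kg_tk'M)-\log V(M)|\le c$ for $M\notin\mathcal M$.

For large $i$ the locus $\mathcal L_i$ is not contained in $\mathcal M$, so by ergodicity $V$ is finite almost everywhere on $\mathcal L_i$.

The averaging measure defining $A$ is symmetric. For $\psi\ge0$ we have
$$2\psi(M)\psi(M')\le\psi(M)^2\frac{V(M')}{V(M)}+\psi(M')^2\frac{V(M)}{V(M')}.$$
Integrating gives $\langle A\psi,\psi\rangle\le\int\psi^2\,(AV/V)\,d\nu_i$. If $\psi$ vanishes where $V<4b$, the right side is at most $\frac34\|\psi\|^2$. For such $\psi$ it follows that
$$\|\psi\|\le4\|A\psi-\psi\|.\tag{1}$$

Given $R>0$, let $\chi$ be the function which is $0$ where $V\le4b$, is $1$ where $V\ge4be^R$, and is linear in $\log V$ in between. For $\psi=\chi|f_i|$ we have
$$\|A\psi-\psi\|\le\big\|A|f_i|-|f_i|\big\|+c/R.$$
The first term tends to zero, so (1) gives
$$\limsup_i\rho_i\{V\ge4be^R\}\le(4c/R)^2.$$

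Taking $\mathcal M$ empty shows that $(\rho_i)$ is tight. Taking $\mathcal M$ to be a proper locus shows that every limit $\rho$ satisfies $\rho(\mathcal M)=0$. Almost invariance implies that $\rho$ is $G$-invariant. There are only countably many loci [EMM], and every ergodic $G$-invariant probability measure is the natural measure on one of them [EM]. Hence $\rho=\nu_{\mathcal H}$.

For the second assertion, the Cauchy–Schwarz inequality gives
$$\int|h|\,|f_i|\,d\nu_i\le\Big(\int|h|^2\,d\rho_i\Big)^{1/2}$$
for bounded continuous $h$. So the measures $f_i\nu_i$ are tight, and any limit has the form $u\,\nu_{\mathcal H}$ with $u\in L^2(\nu_{\mathcal H})$. The function $u$ is $G$-invariant and has mean zero, so it vanishes. ∎

## 4. Almost invariance under Rel

A horizontal Rel vector is contracted by the backward geodesic flow. This suggests applying Mautner's argument, but that argument requires the $f_i$ to be equicontinuous under small Rel moves. We obtain equicontinuity by studying the directions of high frequencies along Rel leaves.

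**Proposition 4.1.** *Let $f_i\in L^2(\mathcal L_i)$ be almost invariant. For every choice of singularity and every $v\in\mathbb R^2$, the lifts to $\widehat{\mathcal H}$ satisfy*
$$\|f_i\circ\tau_v-f_i\|\to0.$$

*Proof.* We work on the preimage of $\mathcal L_i$ in $\widehat{\mathcal H}$, with the lifted probability measure. It suffices to prove the statement along a subsequence of any given subsequence, so we pass to subsequences freely.

*Step 1: frequency measures.* A *window* is a nonnegative $w\in C_c(\mathbb R^2)$ with $\|w\|_2=1$. For a square integrable function $f$, put
$$T_wf(M,\zeta)=\int_{\mathbb R^2}f(\tau_uM)\,w(u)\,e^{-2\pi i\langle\zeta,u\rangle}\,du.$$
Each $\tau_u$ preserves the measure, so $T_w$ is an isometry by Plancherel's theorem. Define a measure on $\mathbb R^2$, of total mass $\|f\|^2$, by
$$d\kappa(f,w)(\zeta)=\Big(\int|T_wf(M,\zeta)|^2\,d\nu_i(M)\Big)\,d\zeta.$$
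Since $T_w$ is an isometry, in the total variation norm we have
$$\|\kappa(f,w)-\kappa(f',w)\|\le(\|f\|+\|f'\|)\,\|f-f'\|.\tag{2}$$
Write $gf=f\circ g^{-1}$ and $gw=w\circ g^{-1}$, and let $\check g$ be the inverse transpose of $g$. Proposition 2.2(i) and a change of variables give
$$\kappa(gf,gw)=\check g_*\kappa(f,w).\tag{3}$$

Now suppose that $f$ is supported in a compact set $K$, and that $w$ is supported in the disc of radius $r$ given by Proposition 2.2(iii). If $u$ and $u+z$ lie in that disc and $\tau_uM\in K$, then $\tau_{u+z}M=\tau_z\tau_uM$. Consequently
$$\begin{aligned}\int e^{2\pi i\langle\zeta,z\rangle}\,d\kappa(f,w)(\zeta)&=\iint f(\tau_{u+z}M)\overline{f(\tau_uM)}\,w(u+z)w(u)\,du\,d\nu_i(M)\\&=\langle f\circ\tau_z,f\rangle\,W(z),\end{aligned}\tag{4}$$
where $W(z)=\int w(u+z)w(u)\,du\in[0,1]$.

The function $W$ is the Fourier transform of the probability measure $\sigma_w=|\widehat w|^2\,d\zeta$. So if $w'$ is a second window supported in the same disc, then
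$$\kappa(f,w)*\sigma_{w'}=\kappa(f,w')*\sigma_w.\tag{5}$$

*Step 2: little mass escapes to infinite frequency.* Compactify $\mathbb R^2$ to a closed disc by adding the circle of directions. Invertible linear maps extend continuously to this disc. Translations also extend, and fix the boundary pointwise. Convolution with a fixed probability measure on $\mathbb R^2$ is therefore continuous for weak convergence on the disc, and does not change the boundary part of a measure.

Let $S$ consist of the two standard unipotent generators of $\mathrm{SL}_2(\mathbb Z)$. They preserve no common probability measure on the circle. By compactness there is $c_0>0$ such that every finite measure $\beta$ on the circle satisfies
$$\max_{g\in S}\|\check g_*\beta-\beta\|\ge c_0\|\beta\|.\tag{6}$$

Fix a small $\varepsilon>0$. By Proposition 3.1 there is a compact $K$ such that $f_i'=f_i1_K$ satisfies $\|f_i-f_i'\|\le\varepsilon$ for all $i$. Choose a window $w$ such that $w$ and the windows $gw$, $g\in S$, are supported in the disc of radius $r$ associated with $K$.

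Pass to a subsequence along which $\kappa(f_i,\cdot)$ and $\kappa(f_i',\cdot)$ converge on the closed disc for each of these three windows. Denote the boundary parts of the limits by $\beta(\cdot)$ and $\beta'(\cdot)$. For $g\in S$ we have:

- $\|\beta(\cdot)-\beta'(\cdot)\|\le2\varepsilon$, by (2).
- $\beta(gw)=\check g_*\beta(w)$, by (2), (3) and almost invariance.
- $\beta'(gw)=\beta'(w)$, by (5).

Thus $\|\check g_*\beta(w)-\beta(w)\|\le4\varepsilon$. By (6), $\|\beta'(w)\|\le C_1\varepsilon$. Here and below $C_1,C_2,C_3$ are absolute constants.

*Step 3: small moves, then all moves.* Let $\kappa'$ be the limit of $\kappa(f_i',w)$. Its mass is at least $1-\varepsilon^2$. By (4),
$$\liminf_i\ W(z)\operatorname{Re}\langle f_i'\circ\tau_z,f_i'\rangle\ge\int_{\mathbb R^2}\cos\big(2\pi\langle\zeta,z\rangle\big)\,d\kappa'(\zeta)-\|\beta'(w)\|.$$
For all sufficiently small $z$ the right side is at least $1-C_2\varepsilon$. For those $z$,
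$$\limsup_i\|f_i\circ\tau_z-f_i\|\le C_3\sqrt\varepsilon.$$

Given $v$, choose $g\in G$ so that $z=gv$ is this small. By Proposition 2.2(i),
$$\|f_i\circ\tau_v-f_i\|=\|(gf_i)\circ\tau_z-gf_i\|\le\|f_i\circ\tau_z-f_i\|+2\|gf_i-f_i\|.$$
Since $\varepsilon$ was arbitrary, the proposition follows. ∎

For a box $B=U\times P$, let $f_i^B(p)$ be the average of $f_i$ over $\{p\}\times P$.

**Corollary 4.2.** *For every box $B$,*
$$\|f_i-f_i^B\circ\operatorname{Per}\|_{L^2(B,\nu_i)}\to0.$$

*Proof.* Two points of $\{p\}\times P$ can be joined inside $B$ by moving one singularity at a time. So the square of the norm above is bounded by a constant times a sum of $n-1$ integrals
$$\int_{|v|\le\operatorname{diam}P}\|f_i\circ\tau_v-f_i\|^2\,dv.$$
These tend to zero by Proposition 4.1 and dominated convergence. ∎

## 5. Passing to the homogeneous space

Suppose, for a contradiction, that $f_i\in L^2_0(\mathcal L_i)$ is almost invariant. We say that a sequence of functions on $\widetilde{\mathcal H}$, $\Omega_0$ or $\pi^{-1}(\Omega_0)$ is *negligible* if its $L^2$ norm on every compact set tends to zero. The norm of the $i$th term is taken with respect to $\nu_i$, $m_i$ or $\mu_i$ respectively.

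**Proposition 5.1.** *There are functions $F_i$ on $\Omega_0$ such that:*

(i) *$F_i\circ h-F_i$ is negligible for every $h\in\Gamma\times G$;*

(ii) *$|F_i|^2m_i\to m_\infty$ and $F_i\,m_i\to0$, when tested against $C_c(\Omega_0)$.*

*Proof.* Proposition 3.1 and Corollary 4.2 show that on the base of any box $B$,
$$|f_i^B|^2m_i\to m_\infty\qquad\text{and}\qquad f_i^B\,m_i\to0.\tag{7}$$
Let $B,B'$ be boxes with bases $U,U'$. We claim that
$$\|f_i^B-f_i^{B'}\|_{L^2(E,m_i)}\to0\quad\text{for every compact }E\subset U\cap U'.\tag{8}$$

Let $U^*$ be the set of points of $U\cap U'$ which have a neighborhood on which this convergence holds. It is open.

Suppose first that $B\cap B'$ contains a point over $p$. Then it contains a smaller box whose base contains $p$. On that box, both $f_i^B\circ\operatorname{Per}$ and $f_i^{B'}\circ\operatorname{Per}$ are close to $f_i$ by Corollary 4.2. Hence $p\in U^*$.

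Suppose next that $p\in U\cap U'$ has a connected fiber. Join $B$ to $B'$ by a path in this fiber, and cover the path by finitely many boxes, with consecutive ones meeting over $p$. Applying the previous case to each consecutive pair again gives $p\in U^*$.

By Theorem 2.1, the compact set $E\smallsetminus U^*$ is therefore $m_\infty$-null. Cover it by an open set whose closure is compact in $U\cap U'$ and has arbitrarily small $m_\infty$-measure. By (7), both $f_i^B$ and $f_i^{B'}$ have small norm there for large $i$. The rest of $E$ is a compact subset of $U^*$. This proves (8).

Choose a locally finite partition of unity $\{\theta_a\}$ on $\Omega_0$, with each $\theta_a$ compactly supported in the base of a box $B_a$. Put
$$F_i=\sum_a\theta_a\,f_i^{B_a}.$$
Then (7) and (8) give (ii). Also (8) and Corollary 4.2 show that $f_i-F_i\circ\operatorname{Per}$ is negligible on $\widetilde{\mathcal H}$.

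The functions $f_i$ are $\Gamma$-invariant and almost $G$-invariant, and $\operatorname{Per}$ is equivariant. So $(F_i\circ h-F_i)\circ\operatorname{Per}$ is negligible for every $h\in\Gamma\times G$. Every compact subset of $\Omega_0$ is covered by the bases of finitely many boxes, and (i) follows. ∎

*Proof of Theorem 2.5.* Let $\mathbf G_0=\pi^{-1}(\Omega_0)$ and $Y_0=\Gamma\backslash\mathbf G_0$. The set $Y_0$ is open, $L$-invariant, and of full $\mu_\infty$-measure. Put $a=\mu_\infty(Y)$.

Fix $\varepsilon>0$. Choose $\chi\in C_c(Y_0)$ with $0\le\chi\le1$, such that $\chi=1$ outside a set of $\mu_\infty$-measure at most $\varepsilon a$. Write
$$\chi(\Gamma x)=\sum_{\gamma\in\Gamma}\Theta(\gamma x)$$
with $\Theta\in C_c(\mathbf G_0)$ nonnegative. Define functions on $Y$ by
$$\Psi_i(\Gamma x)=\sum_{\gamma\in\Gamma}\Theta(\gamma x)\,F_i(\gamma\,\pi(x)).$$
They are supported in a fixed compact subset of $Y_0$.

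On a compact subset of $\mathbf G_0$ only finitely many $\gamma$ contribute to the sum. By Proposition 5.1(i), the sequence $\Psi_i-\chi\cdot(F_i\circ\pi)$ is therefore negligible. Right multiplication by $\ell\in L$ covers an element of $G$. So, by the same proposition,
$$\Psi_i(x\ell)-\Psi_i(x)-\big(\chi(x\ell)-\chi(x)\big)F_i(\pi(x))$$
is negligible as well.

Proposition 5.1(ii) now gives the following limits, with norms taken in $L^2(Y,\mu_i)$:
$$\|\Psi_i\|^2\to\int\chi^2\,d\mu_\infty\ge(1-\varepsilon)a,\qquad\int\Psi_i\,d\mu_i\to0,$$
$$\|\Psi_i(\,\cdot\,\ell)-\Psi_i\|^2\to\int|\chi(\,\cdot\,\ell)-\chi|^2\,d\mu_\infty\le2\varepsilon a.$$

Apply Proposition 3.1 to the constant functions on $\mathcal L_i$. It shows that the $m_i$-measure of the base of a box is bounded below for large $i$. Hence $\liminf_i\mu_i(Y)>0$, and
$$\|\overline{\Psi}_i\|^2=\frac{1}{\mu_i(Y)}\Big|\int\Psi_i\,d\mu_i\Big|^2\to0.$$

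Finally, apply Proposition 2.3 to $\Psi_i$, and pass to the limit using dominated convergence on $Q$. We obtain
$$(1-\varepsilon)a\le2C_0\,\varepsilon a.$$
This is false for small $\varepsilon$. ∎

## 6. Uniform gaps and expanders

*Proof of Theorems 1.1 and 1.2.* Suppose that $f_i\in L_0^2(\mathcal L_i)$ is almost invariant, where the $\mathcal L_i$ are free loci in the principal stratum. Each locus has a spectral gap [AG], so no locus occurs infinitely often. We may thus assume that the $\mathcal L_i$ are distinct. By Lemma 2.4 they form a generic sequence, which contradicts Theorem 2.5.

The last assertion of Theorem 1.2 follows from McMullen's classification [Mc1] and the spectral gap of the two strata. ∎

*Proof of Theorem 1.5.* Enumerate the proper loci as $\mathcal M_1,\mathcal M_2,\dots$, and let $Q_i$ be an exhaustion of $G$ by compact sets. Suppose that the statement fails for each $\mathcal Z_i=\mathcal M_1\cup\dots\cup\mathcal M_i$. Then there are a free locus $\mathcal L_i\not\subset\mathcal Z_i$ and a unit vector $f_i\in L_0^2(\mathcal L_i)$ with $\|gf_i-f_i\|<1/i$ for all $g\in Q_i$. The sequence $(\mathcal L_i)$ is generic, which contradicts Theorem 2.5. ∎

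*Proof of Theorem 1.4.* Write $n=2g-2$. Let $\widetilde{\mathcal B}$ be the space of marked area-one translation tori with $n$ distinguished points. The group $\mathrm{Mod}_{1,n}$ acts on it properly, and freely almost everywhere, commuting with $G$. The quotient $\mathcal B$ has finite volume. A measurable fundamental domain defines a cocycle
$$c:G\times\mathcal B\to\mathrm{Mod}_{1,n},$$
which does not depend on $d$.

Almost every surface in $\mathcal T_d$ covers its period torus with $n$ distinct branch points. It is determined by this torus, rescaled to area one, together with the branch points and the monodromy.

A connected simply branched cover of a torus is primitive exactly when its monodromy group is $S_d$. Indeed, the orbits of the normal subgroup generated by the branch transpositions define the maximal intermediate unbranched cover, and a transitive group generated by transpositions is $S_d$.

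Thus, up to null sets, the $G$-action on $\mathcal T_d$ is the skew product on $\mathcal B\times X_d$ defined by $c$. The product of the volume on $\mathcal B$ with counting measure is invariant and in the Lebesgue class. After normalization it therefore equals $\nu_{\mathcal T_d}$.

If the graphs are not expanders, there are unit vectors $\varphi_i$ of mean zero on sets $X_{d_i}$ which are asymptotically invariant under the generators. They are then asymptotically invariant under each element of $\mathrm{Mod}_{1,n}$. Put $f_i(b,x)=\varphi_i(x)$. With all measures normalized, these are unit vectors in $L_0^2(\mathcal T_{d_i})$. For each $g\in G$, dominated convergence gives
$$\|f_i\circ g-f_i\|^2=\int_{\mathcal B}\|\varphi_i\circ c(g,b)-\varphi_i\|^2\,db\to0.$$
This contradicts Theorem 1.1. ∎

## References

[AG] A. Avila and S. Gouëzel, *Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichmüller flow*, Ann. of Math. 178 (2013).

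[AGY] A. Avila, S. Gouëzel and J.-C. Yoccoz, *Exponential mixing for the Teichmüller flow*, Publ. Math. IHÉS 104 (2006).

[BSW] M. Bainbridge, J. Smillie and B. Weiss, *Horocycle dynamics: new invariants and eigenform loci in the stratum $\mathcal H(1,1)$*, Mem. Amer. Math. Soc. 280 (2022).

[BE] I. Berstein and A. Edmonds, *On the classification of generic branched coverings of surfaces*, Illinois J. Math. 28 (1984).

[Bu] M. Burger, *Kazhdan constants for $\mathrm{SL}(3,\mathbb Z)$*, J. Reine Angew. Math. 413 (1991).

[CDF] G. Calsamiglia, B. Deroin and S. Francaviglia, *A transfer principle: from periods to isoperiodic foliations*, Geom. Funct. Anal. 33 (2023).

[C] K. Calta, *Veech surfaces and complete periodicity in genus two*, J. Amer. Math. Soc. 17 (2004).

[EMV] M. Einsiedler, G. Margulis and A. Venkatesh, *Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces*, Invent. Math. 177 (2009).

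[EMcR] J. Ellenberg and D. B. McReynolds, *Arithmetic Veech sublattices of $\mathrm{SL}(2,\mathbb Z)$*, Duke Math. J. 161 (2012).

[EM] A. Eskin and M. Mirzakhani, *Invariant and stationary measures for the $\mathrm{SL}(2,\mathbb R)$ action on moduli space*, Publ. Math. IHÉS 127 (2018).

[EMM] A. Eskin, M. Mirzakhani and A. Mohammadi, *Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\mathbb R)$ action on moduli space*, Ann. of Math. 182 (2015).

[GK] D. Gabai and W. Kazez, *The classification of maps of surfaces*, Invent. Math. 90 (1987).

[GJ] S. Gelbart and H. Jacquet, *A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$*, Ann. Sci. Éc. Norm. Supér. 11 (1978).

[JM] L. Jeffreys and C. Matheus, *Non-planarity of $\mathrm{SL}(2,\mathbb Z)$-orbits of origamis*, Bull. Lond. Math. Soc. 55 (2023).

[Ka] M. Kapovich, *Periods of abelian differentials and dynamics*, Contemp. Math. 744 (2020).

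[Kz] D. Kazhdan, *On the connection of the dual space of a group with the structure of its closed subgroups*, Funct. Anal. Appl. 1 (1967).

[Ma] M. Magee, *On Selberg's eigenvalue conjecture for moduli spaces of abelian differentials*, Compos. Math. 155 (2019).

[Mc1] C. McMullen, *Dynamics of $\mathrm{SL}_2(\mathbb R)$ over moduli space in genus two*, Ann. of Math. 165 (2007).

[Mc2] C. McMullen, *Moduli spaces of isoperiodic forms on Riemann surfaces*, Duke Math. J. 163 (2014).

[MW] Y. Minsky and B. Weiss, *Cohomology classes represented by measured foliations, and Mahler's question for interval exchanges*, Ann. Sci. Éc. Norm. Supér. 47 (2014).

[MS] S. Mozes and N. Shah, *On the space of ergodic invariant measures of unipotent flows*, Ergodic Theory Dynam. Systems 15 (1995).

[R] M. Ratner, *The rate of mixing for geodesic and horocycle flows*, Ergodic Theory Dynam. Systems 7 (1987).

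[Se] A. Selberg, *On the estimation of Fourier coefficients of modular forms*, Proc. Sympos. Pure Math. 8 (1965).

[Wi] K. Winsor, *Dynamics of the absolute period foliation of a stratum of holomorphic 1-forms*, arXiv:2109.12669.
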